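# Kottwitz's conjecture for the intersection cohomology of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kottwitz conjectured that Frobenius–Hecke traces on the intersection cohomology of the Baily–Borel compactification of a Shimura variety are given by the stable trace formulas of the elliptic endoscopic groups. Under his standing hypothesis on the centre, we prove this for all Shimura varieties of abelian type, at every hyperspecial prime and for every positive power of Frobenius. For Shimura varieties of any type, we show that the conjecture follows from its analogue for compactly supported cohomology. We remove the boundary terms in large weight with an auxiliary Hecke operator, and then reach every weight by ℓ-adic interpolation.

## 1. Introduction

Let $(G,X)$ be a Shimura datum with reflex field $E$, and put $d=\dim X$. As in [K], we assume throughout that **the centre of $G$ has the same rank over $\mathbb Q$ as over $\mathbb R$**. This holds for all data of Hodge type and all adjoint data.

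Fix a prime $\ell$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Let $Y_K$ be the Shimura variety of neat level $K$, and let $j:Y_K\to Y_K^*$ be its Baily–Borel compactification. An irreducible algebraic representation $V$ of $G$ gives a local system $\underline V$. Put
$$H^i_c(V)=\varinjlim_K H^i_c(Y_{K,\bar E},\underline V),\qquad IH^i(V)=\varinjlim_K IH^i(Y^*_{K,\bar E},\underline V).$$
We write $\operatorname{Tr}$ for an alternating sum of traces.

Arthur [A1] and Goresky–Kottwitz–MacPherson [GKM] expressed the traces of Hecke operators on $IH^*(V)$ through stable discrete series characters. The arithmetic problem behind these formulas is to include Frobenius.

Let $p\ne\ell$, let $K_p\subset G(\mathbb Q_p)$ be hyperspecial, and let $\Phi$ be a geometric Frobenius at a place $\mathfrak p\mid p$ of $E$. Let $f=f^p1_{K_p}$, with $f^p\in C_c^\infty(G(\mathbb A_f^p))$. To $(V,f^p,m)$, Kottwitz [K, §§7, 10] attached a function $f_m^H$ on each elliptic endoscopic group $H$. He conjectured that
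$$\operatorname{Tr}(\Phi^m\times f\mid H_c^*(V))=\sum_H\iota(G,H)\,ST^H_e(f_m^H)\qquad(m\gg0),\tag{C}$$
$$\operatorname{Tr}(\Phi^m\times f\mid IH^*(V))=\sum_H\iota(G,H)\,ST^H(f_m^H).\tag{I}$$
Here $ST^H$ is the stable trace formula and $ST^H_e$ is its elliptic part. It is $ST^H$ that has a spectral expansion, so (I) is the identity that connects the Galois action with automorphic forms.

**Previous results.** Kisin, Shin and Zhu [KSZ, Theorem 1] proved (C) for all data of abelian type, extending Kottwitz's theorem for PEL types A and C.

For noncompact varieties, (I) was known in some low-dimensional cases, such as [LR], and in three families:

- certain unitary similitude groups over $\mathbb Q$ (Morel [M2]);
- Siegel modular varieties (Morel [M1, M3]);
- $SO(n,2)$, for almost all $p$ and all large $m$ (Zhu [Zh]).

Each proof computes the boundary terms on both sides and matches them by identities specific to the group. The November 2026 version of [KSZ] leaves the general case open.

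**Theorem 1.** *If $(G,X)$ is of abelian type, then (I) holds for every $V$, every hyperspecial prime $p\neq\ell$, every $f^p$ and every $m\ge1$.*

By [KSZ], this is a consequence of the following theorem, which also applies to the exceptional types.

**Theorem 2.** *Let $(G,X)$ be of any type, and fix $\mathfrak p$ and $K_p$. If (C) holds for all $V$ and $f^p$, then (I) holds for all $V$, $f^p$ and $m\ge1$.*

We deduce an expression for the zeta function of the kind Langlands predicted. Let $r$ be the representation of ${}^LG_E$ attached to $(G,X)$. Its restriction to an endoscopic datum splits into eigenspaces $r_{H,z}$ for the semisimple element of the datum, indexed by the eigenvalues $z$. Put
$$\zeta^S(s)=\prod_{\mathfrak p\nmid S}\prod_i\det\bigl(1-N\mathfrak p^{-s}\Phi_{\mathfrak p}\mid IH^i(V)^K\bigr)^{(-1)^{i+1}}.$$

**Corollary 3.** *Let $(G,X)$ be of abelian type and let $S$ be a sufficiently large finite set of places. There are finitely many pairs $(H,c)$, with $c$ a Hecke eigensystem in the stable discrete spectrum of $H$, and constants $b(H,c)$ such that*
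$$\log\zeta^S(s)=\sum_{H,c}\ \sum_z b(H,c)\,z\,\log L^S(s-d/2,\,c,\,r_{H,z}).$$

We do not prove (C) beyond abelian type. Nor do we rewrite (I) in terms of Arthur parameters, which requires the endoscopic classification.

**Method.** We place $V=V_0$ in a ray of representations $V_t$. For large $t$, the differences $IH-H_c$ and $ST-ST_e$ are built from Hecke eigenvalues that are far from unitary. A Hecke operator at an auxiliary prime removes both differences, as in the Manin–Drinfeld principle. This proves (I) for large $t$. We then show that both sides of (I), as sequences in $t$, are determined ℓ-adically by their tails. Varying traces ℓ-adically in the weight is familiar from the work of Koike, Hida and Urban.

In §§4–5 we assume, as Kottwitz does, that $G_{\rm der}$ is simply connected. Section 6 removes this assumption.

## 2. A ray of weights

Fix a minimal $\mathbb Q$-parabolic subgroup of $G$. Inside it choose a maximal split torus, and a Borel pair over $\mathbb C$ whose torus contains that split torus. Let $W$ be the absolute Weyl group, $\rho$ the half-sum of the positive roots, and $\lambda$ the highest weight of $V$.

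Choose an integer $\kappa\ge1$ such that $\kappa$ times the projection of $\lambda+\rho$ to the span of the roots lies in the root lattice. Call this element $\delta$. For integers $t\ge0$, let $V_t$ have highest weight $\lambda_t=\lambda+t\delta$. All $V_t$ have the same central character. For every cocharacter $\nu$ of the torus with values in $G_{\rm der}$,
$$\langle w(\lambda_t+\rho),\nu\rangle=(1+\kappa t)\langle w(\lambda+\rho),\nu\rangle .\tag{1}$$

Let $u$ act on sequences $a:\mathbb Z_{\ge0}\to\overline{\mathbb Q}_\ell$ by $(ua)(t)=a(t+1)$. Absolute values in this section are ℓ-adic.

- Call $a$ *recurrent* if $P(u)a=0$ for some polynomial $P$ with $P(0)\ne0$.
- Call $a$ *tame* if there is a compact set $\Sigma\subset\overline{\mathbb Q}_\ell^\times$ such that $(Q(u)^na)(t)\to0$ as $n\to\infty$, for every $t$ and every polynomial $Q$ with $\sup_\Sigma|Q|<1$.

**Lemma 2.1.**

(a) *Tame sequences form a vector space, stable under multiplication by $\beta^t$ for $\beta\neq0$.*

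(b) *A tame sequence that vanishes for large $t$ vanishes identically.*

(c) *Recurrent sequences are tame.*

(d) *A sequence $a$ is tame if there are a compact set $\Omega\subset G(\mathbb Q_\ell)$ and a constant $C$ such that, for all finitely supported $(c_t)$,*
$$\Bigl|\sum c_ta(t)\Bigr|\le C\sup_{x\in\Omega}\Bigl|\sum c_t\operatorname{tr}(x\mid V_t)\Bigr|.\tag{2}$$

*Proof.* (a) Take unions of the sets $\Sigma$, or replace $\Sigma$ by $\beta\Sigma$.

(b) Cover $\Sigma$ by finitely many discs $|x-c_i|\le|\ell c_i|$, with $0<|c_1|\le|c_2|\le\cdots$. On the $k$-th disc, $|1-x/c_i|$ is at most $1$ for $i>k$, at most $|\ell|$ for $i=k$, and bounded for $i<k$. Choosing $n_1,n_2,\dots$ successively large, we obtain $Q=\prod(1-u/c_i)^{n_i}$ with $Q(0)=1$ and $\sup_\Sigma|Q|<1$. If $t$ were the last index with $a(t)\ne0$, we would have $(Q(u)^na)(t)=a(t)$ for all $n$. This contradicts tameness.

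(d) By Weyl's character formula, the sequence $\chi_t(x)=\operatorname{tr}(x\mid V_t)$ is killed by
$$P_x(u)=\prod_{w\in W}\bigl(u-(w\delta)(x)\bigr).$$
The coefficients of $P_x$ are regular class functions on $G$, and $P_x(0)\neq0$. The roots of all the $P_x$, $x\in\Omega$, lie in one finite extension of $\mathbb Q_\ell$. They form a compact set $\Sigma$ not containing $0$.

Suppose $\sup_\Sigma|Q|<1$. Let $\mathbb L/\mathbb Q_\ell$ be a sufficiently large finite extension, and consider the finite free $C(\Omega,\mathbb L)$-algebra $C(\Omega,\mathbb L)[u]/(P)$. The non-leading coefficients of the characteristic polynomial of $Q(u)$ have sup norm less than $1$. By Cayley–Hamilton, $Q(u)^n\to0$ in this algebra. Hence $(Q(u)^n\chi)_t\to0$ uniformly on $\Omega$, and (2) gives the claim.

The same Cayley–Hamilton argument with constant coefficients proves (c). ∎

## 3. The cohomological side

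### 3.1. Compactifications

For a standard parabolic subgroup $P=M_PN_P$, let $A_P$ be the maximal split central torus of $M_P$. By Kostant's theorem, $H^*(\operatorname{Lie}N_P,V)$ is a sum of irreducible $M_P$-modules $V^P_w$ of highest weights $w(\lambda+\rho)-\rho$. We use the following known facts.

**(B1)** [Pi, 6.3, 12.3] The strata $Z_0,\dots,Z_{k_0}$ of $Y_K^*$ are indexed by the standard admissible parabolic subgroups $Q_0=G,Q_1,\dots,Q_{k_0}$. We order them by decreasing dimension. There are locally constant maps $Z_k\to Q_k(\mathbb A_f)\backslash G(\mathbb A_f)/K$. The strata and the fibres of these maps are defined over $E$.

For $k\ge1$ fix a nonzero dominant cocharacter $\nu_k$ of $A_{Q_k}\cap G_{\rm der}$, and put
$$W_k^\pm=\{w\in W:\ \pm\langle w(\lambda+\rho),\nu_k\rangle>0\}.$$
By (1), these sets do not change when $V$ is replaced by $V_t$.

**(B2)** [GHM], [GKM, §7] The reductive Borel–Serre compactification $\hat Y_K$ of $Y_K(\mathbb C)$ has strata $i_P:Y_P\to\hat Y_K$ indexed by all standard $P$. The closure $\hat Y_P=\bigcup_{P'\subset P}Y_{P'}$ is a finite disjoint union of such compactifications for $M_P$. It maps continuously to $P(\mathbb A_f)\backslash G(\mathbb A_f)/K$. The cohomology sheaves of $Ri_{G*}\underline V$ on $Y_P$ are the local systems attached to $H^*(\operatorname{Lie}N_P,V)$.

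**(B3)** [Zu], [GHM] The identity of $Y_K(\mathbb C)$ extends to a proper map $\pi:\hat Y_K\to Y_K^*(\mathbb C)$. Each $\pi^{-1}Z_k$ is a union of strata $Y_P$ with $P\subset Q_k$, and $\pi$ respects the maps to double cosets.

**(B4)** [GHM, 23.2] The two middle weighted complexes $\mathcal W^>$ and $\mathcal W^\ge$ on $\hat Y_K$ satisfy
$$R\pi_*\mathcal W^>\simeq R\pi_*\mathcal W^\ge\simeq IC,$$
where $IC$ is the intersection complex extending $\underline V$. Let $k\geq1$ and $P\subset Q_k$. By construction, the cohomology sheaves of $i_P^*\mathcal W^>$ are sums of $\underline V{}^P_w$ with $w\in W_k^+$. By Verdier duality, which exchanges the two middle profiles, those of $i_P^!\mathcal W^\ge$ are sums of $\underline V{}^P_w$ with $w\in W_k^-$. See also [GKM, 7.7, 7.14] and [GM].

All these descriptions are compatible with the finite transition maps $[g]$, $g\in G(\mathbb A_f)$, between different levels.

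### 3.2. Local Hecke operators

A *Hecke system* on either tower of compactifications is a family $F=(F_K)$ of bounded constructible complexes with compatible maps $F_K\to[g]_*F_{K'}$. We require that, for $K'$ normal in $K$, these maps identify $F_K$ with the $K/K'$-invariant summand of $[1]_*F_{K'}$. Then $\mathcal H^n(F)=\varinjlim_K\mathbb H^n(F_K)$ is an admissible representation of $G(\mathbb A_f)$. For étale systems defined over $E$ we take cohomology over $\bar E$, and Galois acts as well.

The maps $[g]$ are finite and respect strata. Hence cohomology sheaves, $R\pi_*$, and the functors $i^*,i^!,i_!,Ri_*$ for unions of strata all preserve Hecke systems. The usual triangles are compatible with these structures. So are the isomorphisms in (B4), since a map of intersection complexes is determined on the open stratum.

Let $\mathcal C_P$ be the algebra of locally constant functions on $P(\mathbb A_f)\backslash G(\mathbb A_f)$. A *$P$-module* will mean an admissible representation of $G(\mathbb A_f)$ with a compatible action of $\mathcal C_P$. For example, $\mathcal H^n(F)$ is a $P$-module if $F$ is supported on $\hat Y_P$. Every $P$-module is, functorially, an unnormalized induction $\operatorname{Ind}_{P(\mathbb A_f)}^{G(\mathbb A_f)}\sigma$ with $\sigma$ admissible [BZ, §2].

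The group $N_P(\mathbb A_f)$ acts trivially on $\sigma$, by the following standard argument. Let $v$ be a prime and let $U\subset P(\mathbb A_f)$ be a small compact open subgroup compatible with the Levi decomposition. Choose $z\in A_P(\mathbb Q_v)$ contracting $N_P(\mathbb Q_v)$, with $zUz^{-1}\subset U$. Then $\sigma^U\subset z\sigma^U$, and the dimensions agree. So $\sigma^U$ is fixed by every $z^{-n}Uz^n$, and hence by $N_P(\mathbb Q_v)$.

For $z\in A_P(\mathbb Q)$ we may therefore define an endomorphism of any $P$-module by
$$(a_zs)(g)=\sigma(z)s(g)=s(zg).$$
These are adelic versions of Looijenga's local Hecke operators [Lo]. They commute with one another and with all maps of $P$-modules. If $P\subset P'$ and $z\in A_{P'}(\mathbb Q)$, induction in stages shows that the $P$-module and $P'$-module structures give the same $a_z$.

Fix a prime $q$ at which $G$ is split, and put $a_k=a_{\nu_k(q)}$. For $P\subset Q_k$, the element $\nu_k(q)$ is rational, central in $M_P$, and acts trivially on its symmetric space. Hence
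$$a_k\text{ acts on }\mathcal H^n(i_{P!}\underline V{}^P_w)\text{ by }x_{k,w}=q^{\langle w(\lambda+\rho)-\rho,\nu_k\rangle}.\tag{3}$$

Let $\hat T$ be the dual torus, so that Satake parameters at $q$ are points of $\hat T/W$.

**Proposition 3.1.** *Let $K=K^qK_q$ with $K_q$ hyperspecial.*

(a) *The Satake parameters at $q$ of all the spaces $IH^n(V_t)^K$ lie in one compact subset of $\hat T/W$.*

(b) *Those of the kernel and cokernel of $H^n_c(V_t)^K\to IH^n(V_t)^K$ avoid any given compact set once $t$ is large.*

*Proof.* (a) By Zucker's conjecture [Lo, SS], intersection cohomology is $L^2$-cohomology. The representations that occur are thus unitary after a twist independent of $t$. Unitary Satake parameters form a bounded set.

(b) By (B4), the kernel and cokernel are built from subquotients of the spaces $\mathcal H^*(i_{P!}(\underline V_t)^P_w)^K$, with $P\subset Q_k$, $k\ge1$ and $w\in W_k^+$. The component of $\nu_k(q)$ away from $q$ lies in a compact group, so its eigenvalues on the inducing representation are roots of unity. By (3), each Satake parameter has a representative $c\in\hat T$ with
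$$|\nu_k(c)|=q^{\langle w(\lambda_t+\rho),\nu_k\rangle}.$$
This tends to infinity by (1). ∎

### 3.3. A Galois-equivariant formula for intersection cohomology

Let $i_k$ be the inclusion of $Z_k$. Let $F_k$ be the derived direct image of the restriction of $IC$ to the open set $Z_0\cup\dots\cup Z_k$. Thus $F_0=Rj_*\underline V$ and $F_{k_0}=IC$. For $k\ge1$ put
$$T_k=Ri_{k*}i_k^*,\qquad C_k=Ri_{k*}i_k^!IC.$$
There are distinguished triangles, the second obtained by applying $T_k$ to the first:
$$C_k\to F_k\to F_{k-1},\qquad C_k\to T_kIC\to T_kF_{k-1}.\tag{4}$$
For $I=\{k_1<\dots<k_s\}\subset\{1,\dots,k_0\}$, put $T_I=T_{k_s}\cdots T_{k_1}$ and $P_I=\bigcap_{k\in I}Q_k$.

Let $F$ be any of the systems in (4). By (B1), each algebra $\mathcal C_{Q_k}$ with $k\in I$ acts on $\mathcal H^n(T_IF)$. The action is functorial in $F$ and commutes with Galois.

By proper base change, $T_IF$ is $R\pi_*$ of the corresponding construction on $\hat Y$, in which $Z_k$ is replaced by $\pi^{-1}Z_k$. That complex is supported on $\bigcap_{k\in I}\hat Y_{Q_k}=\hat Y_{P_I}$. The algebras $\mathcal C_{Q_k}$ generate $\mathcal C_{P_I}$. Therefore $\mathcal H^n(T_IF)$ is a $P_I$-module, functorially in $F$. In particular, the operators $a_k$ for $k\in I$ act on it and commute with Galois.

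**Lemma 3.2.**

(a) *For $k\in I$, the eigenvalues of $a_k$ on $\mathcal H^*(T_IF_0)$ are among the $x_{k,w}$, $w\in W$.*

(b) *Let $k\geq 1$ and $I\subset\{k+1,\dots,k_0\}$. The eigenvalues of $a_k$ on $\mathcal H^*(T_IT_kIC)$ are among the $x_{k,w}$ with $w\in W_k^+$. Those on $\mathcal H^*(T_IC_k)$ are among the $x_{k,w}$ with $w\in W_k^-$.*

*Proof.* Let $\Lambda$ be $W$ or $W_k^\pm$; we allow $k=0$ if $\Lambda=W$. Consider Hecke systems on locally closed unions of strata of $\hat Y$. Say that such a system has *type* $(k,\Lambda)$ if it is supported in $\hat Y_{Q_k}$ and its cohomology sheaves on each $Y_P$ are successive extensions of the irreducible systems $\underline V{}_w^P$ with $w\in\Lambda$. By (3), on the cohomology of a system of this type on $\hat Y$, the operator $a_k$ has only the eigenvalues $x_{k,w}$, $w\in\Lambda$.

Restriction preserves the type. We claim that direct image does too. If $P\subset Q_k$ and $w\in\Lambda$, then $Ri_{P*}\underline V{}^P_w$ has type $(k,\Lambda)$. This follows from (B2) and Kostant's theorem for $M_P$, whose Weyl group fixes $\nu_k$.

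For a general inclusion $i$, dévissage reduces the claim to the extension by zero of one system $\underline V{}_w^P$. This differs from $i^*Ri_{P*}\underline V{}_w^P$ by a system of the same type supported on smaller strata. Since $Ri_*i^*Ri_{P*}=Ri_{P*}$, the claim follows by induction on $\dim Y_P$.

Now (a) follows from (B2), and the first part of (b) follows from (B4) for $\mathcal W^>$. For the second part use $\mathcal W^\ge$. The complex on $\hat Y$ that gives $C_k$ is then a successive extension of the complexes $Ri_{P*}i_P^!\mathcal W^\ge$ with $Y_P\subset\pi^{-1}Z_k$. These have type $(k,W_k^-)$. ∎

For a $P_I$-module $\mathcal H$, let $\mathcal H^{I,-}$ be the sum of the joint generalized eigenspaces on which, for every $k\in I$, the eigenvalue of $a_k$ is $x_{k,w}$ for some $w\in W_k^-$. This functor is exact. The next formula is an analogue of Morel's formula [M1], with local Hecke operators in place of Frobenius weights.

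**Proposition 3.3.** *For all $\tau\in\operatorname{Gal}(\bar E/E)$ and $f\in C_c^\infty(G(\mathbb A_f))$,*
$$\operatorname{Tr}(\tau\times f\mid IH^*(V))=\sum_I(-1)^{|I|}\operatorname{Tr}\bigl(\tau\times f\mid\mathcal H^*(T_IRj_*\underline V)^{I,-}\bigr).$$

*Proof.* For $I\subset\{k+1,\dots,k_0\}$, let $c(I,k)$ be the trace on $\mathcal H^*(T_IF_k)^{I,-}$. For $k\geq1$, the first triangle in (4) shows that $c(I,k)-c(I,k-1)$ is the trace on $\mathcal H^*(T_IC_k)^{I,-}$.

Apply $\mathcal H^*(T_I\,\cdot)^{I\cup\{k\},-}$ to the second triangle. By Lemma 3.2(b), the middle term vanishes and the first term is $\mathcal H^*(T_IC_k)^{I,-}$. Hence
$$c(I,k)=c(I,k-1)-c(I\cup\{k\},k-1).$$
Iterate, starting from $c(\emptyset,k_0)$. ∎

### 3.4. Dependence on the weight

**Lemma 3.4.** *Fix $\tau$, $f$, $I$ and $z\in A_{P_I}(\mathbb Q)$. The sequence*
$$t\mapsto\operatorname{Tr}\bigl(\tau\,a_z f\mid\mathcal H^*(T_IRj_*\underline V_t)\bigr)$$
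*is tame.*

*Proof. Reduction to a correspondence.* Suppose $f$ is left invariant under a compact open subgroup $K_0$. For a $K_0$-invariant vector $s$ we have $(a_zs)(g)=s(g\cdot g^{-1}zg)$, and the coset $g^{-1}zgK_0$ is locally constant in $g$. The space $P_I(\mathbb A_f)\backslash G(\mathbb A_f)$ is compact. So there are finitely many $\varphi_i\in\mathcal C_{P_I}$ and $g_i\in G(\mathbb A_f)$ such that $a_zs=\sum\varphi_i\cdot g_is$ for every $K_0$-invariant vector $s$ in every $P_I$-module.

By linearity, it suffices to treat operators $\tau\,\varphi\,[KgK]$ at a small level $K=K_\ell K^\ell$, where $\varphi$ is a product of $K$-invariant idempotents from the algebras $\mathcal C_{Q_k}$, $k\in I$. We prove (2) for such an operator, with $\Omega=K_\ell g_\ell K_\ell$. The tool is the noncommutative trace, as in [De, Rapport, §4].

*Finite coefficients.* A finite $\ell$-primary $K_\ell$-module $M$ gives a local system $\underline M$ on $Y_K$ defined over $E$. Put
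$$\Psi(M)=R\Gamma(Y^*_{K,\bar E},T_IRj_*\underline M).$$
Suppose $\alpha:\Omega\to\operatorname{Hom}(M,M')$ satisfies $\alpha(kxk')=k\alpha(x)k'$ for $k,k'\in K_\ell$. Then $\alpha$ defines a cohomological correspondence from $\underline M$ to $\underline M'$ over the Hecke correspondence. On sections over the tower it is given by
$$s\longmapsto\Bigl(y\mapsto\sum_{x\in KgK/K}\alpha(x_\ell)s(yx)\Bigr).$$
Composing with $\varphi$ and $\tau$ gives a map $U_\alpha:\Psi(M)\to\Psi(M')$, natural in $(M,M',\alpha)$.

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ that splits $G$. For $n\ge1$ and an open normal subgroup $J\subset K_\ell$, put
$$R=(\mathcal O/\ell^n)[K_\ell/J],\qquad B=(\mathcal O/\ell^n)[J\backslash\Omega/J].$$
Then $B$ is an $R$-bimodule. The functors that make up $\Psi$ preserve constructibility, have finite cohomological dimension, and satisfy the projection formula for constant coefficient modules [De, Rapport and Finitude]. So $\Psi(R)$ is represented by a bounded complex $D$ of finite projective right $R$-modules, and $\Psi(M)\simeq D\otimes_RM$ for $R$-modules $M$.

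The universal map $\alpha(x):R\to B$, $a\mapsto xa$, is right $R$-linear. It therefore gives a chain map $D\to D\otimes_RB$. Write each term of $D$ as a summand of a finite free module. Let $b=\sum_x b_x x\in B$ be the alternating sum of the diagonal entries of the resulting matrices.

Now let $M$ be an $R$-module that is finite free over $\mathcal O/\ell^n$, with a map $\alpha:\Omega\to\operatorname{End}(M)$ as above. By naturality, $U_\alpha$ is the composite
$$D\otimes_RM\to D\otimes_RB\otimes_RM\xrightarrow{\ \alpha\ }D\otimes_RM .$$
Consequently
$$\operatorname{Tr}(U_\alpha\mid\Psi(M))=\sum_xb_x\operatorname{tr}\alpha(x).\tag{5}$$
The coefficients $b_x$ do not depend on $(M,\alpha)$.

*Passage to the limit.* Take finitely many of the $V_t$, with $K_\ell$-stable $\mathcal O$-lattices. Choose $e$ such that $\alpha(x)=\ell^ex$ preserves all these lattices for all $x\in\Omega$. For each $n$, choose $J$ acting trivially on the lattices modulo $\ell^n$. Let $a(t)$ be the trace of $\tau\varphi[KgK]$ with coefficients $V_t$. Then (5) gives, simultaneously for these $t$,
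$$\ell^ea(t)\equiv\sum_xb_x\,\ell^e\operatorname{tr}(x\mid V_t)\pmod{\ell^n},$$
where we have lifted the $b_x$ to $\mathcal O$ and the $x$ to $\Omega$. Take a linear combination, apply the ultrametric inequality, and let $n\to\infty$. This gives (2) with $C=1$, and Lemma 2.1(d) applies. ∎

**Proposition 3.5.** *There is a sequence $\Delta(t)$, a finite linear combination of sequences $\beta^t$ with $\beta\ne0$, such that $\Delta(0)\neq0$ and*
$$t\mapsto\Delta(t)\operatorname{Tr}(\tau\times f\mid IH^*(V_t))$$
*is tame for all $\tau$ and $f$.*

*Proof.* For $V_t$, each eigenvalue $x_{k,w}(t)$ has the form $b\beta^t$. Consider the polynomials
$$A_k(x)=\prod_{w\notin W_k^-}(x-x_{k,w}(t)),\qquad B_k(x)=\prod_{w\in W_k^-}(x-x_{k,w}(t)).$$
By (1) they are coprime for every $t\ge0$. Their resultant can be written $\Delta_k(t)=A_k'A_k+B'_kB_k$, where $A_k'$ and $B_k'$ are polynomials in $x$ and the $x_{k,w}(t)$. The polynomial $A'_kA_k$ equals $\Delta_k(t)$ at the roots of $B_k$ and vanishes at the roots of $A_k$.

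By Lemma 3.2(a), the $I$-th trace in Proposition 3.3, multiplied by $\prod_{k\in I}\Delta_k(t)$, equals
$$\operatorname{Tr}\Bigl(\tau f\prod_{k\in I}(A_k'A_k)(a_k)\Bigm|\mathcal H^*(T_IRj_*\underline V_t)\Bigr).$$
This is tame by Lemmas 3.4 and 2.1(a). Take $\Delta=\prod_k\Delta_k$. ∎

## 4. The automorphic side

### 4.1. The stable trace formula

A reductive $\mathbb Q$-group $M$ is *cuspidal* if $(M/A_M)_{\mathbb R}$ has an anisotropic maximal torus. Let $M$ be quasi-split and cuspidal. Let $\Pi$ be a discrete series $L$-packet of $M(\mathbb R)$, whose central character need not be unitary. Write $\Theta_\Pi$ for its stable character and $\Lambda_\Pi$ for its infinitesimal character. For a cuspidal Levi subgroup $L$, let $\Phi^M_L(\cdot,\Theta_\Pi)$ be the continuous extension of $|D_L^M|^{1/2}\Theta_\Pi$ to the elliptic elements of $L(\mathbb R)$ [GKM, Lemma 4.1].

For a stably invariant function $\Theta$ on these elements and $\phi\in C_c^\infty(L(\mathbb A_f))$, put
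$$\mathcal E^L(\Theta,\phi)=\sum_\gamma b^L(\gamma)\,\Theta(\gamma^{-1})\,SO_\gamma(\phi).$$
The sum runs over the stable semisimple classes in $L(\mathbb Q)$ that are elliptic over $\mathbb R$. The volume factor $b^L(\gamma)$ depends only on $L$ and the centralizer of $\gamma$. Only a finite set of classes, determined by $\phi$, contributes. For $\phi\in C_c^\infty(M(\mathbb A_f))$, with constant terms $\phi_L$, put
$$\mathcal S^M(\Pi,\phi)=\sum_Lc(M,L)\,\mathcal E^L\bigl(\Phi_L^M(\cdot,\Theta_\Pi),\phi_L\bigr).\tag{6}$$
Here $L$ runs over conjugacy classes of cuspidal Levi subgroups, and $c(M,M)=1$. The values of $b^L(\gamma)$ and $c(M,L)$ are given in [M2, §5.4] and [Zh, §8]; we do not need them.

For $f_\infty$ stable cuspidal, the distributions in (C) and (I) are
$$ST_e^M(f_\infty\phi)=\sum_\Pi\Theta_\Pi(f_\infty)\,\mathcal E^M(\Theta_\Pi,\phi),\qquad ST^M(f_\infty\phi)=\sum_\Pi\Theta_\Pi(f_\infty)\,\mathcal S^M(\Pi,\phi).$$
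The second is Kottwitz's stable form of the formula of [A1] and [GKM]. We use the following theorem.

**(S)** *For $f_\infty$ stable cuspidal, $ST^M(f_\infty\phi)$ equals Arthur's stable discrete distribution $S^M_{\rm disc}(f_\infty\phi)$.*

This goes back to unpublished work of Kottwitz and is proved by Peng [Pe]; see also [Zh, §9]. Peng uses Arthur's stabilization [A2]. The weighted fundamental lemma needed there is due to Chaudouard–Laumon and, for non-split groups, to Halleck-Dubé [HD].

Suppose $M$ is unramified at $p$ and split at $q$. Let $\chi$ be a character of $M(\mathbb Q_p)$ coming from $H^1(W_{\mathbb Q_p},Z(\hat M))$. A hat on a function denotes its Satake transform.

**Lemma 4.1.** *Fix $\phi^{p,q}$ and $\chi$. For each $\Pi$ there is a finite expansion, valid for all spherical $\phi_p$ and $\phi_q$,*
$$\mathcal S^M(\Pi,\phi^{p,q}\cdot\chi\phi_p\cdot\phi_q)=\sum_ib_i\,\hat\phi_p(c_{i,p})\,\hat\phi_q(c_{i,q}),$$
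*with distinct pairs $(c_{i,p},c_{i,q})$ and $b_i\ne0$. Moreover:*

(a) *If $\Pi$ varies with fixed central character on $A_M(\mathbb R)^0$, the $c_{i,q}$ remain in a compact set.*

(b) *For $y\in X_*(A_M)$ we have $|y(c_{i,q})|=q^{-\operatorname{Re}\langle\Lambda_\Pi,y\rangle}$.*

*Proof.* Apply (S). By definition,
$$S^M_{\rm disc}(f)=I^M_{\rm disc}(f)-\sum_{M'}\iota(M,M')S^{M'}_{\rm disc}(f^{M'}),$$
where $M'$ runs over the proper elliptic endoscopic data, with $z$-extensions where needed.

At fixed level and infinitesimal character, $I_{\rm disc}$ is a finite combination of traces of irreducible representations. These are unitary after a twist determined by the central character, so their Satake parameters are bounded. Only a finite list of data $M'$, determined by $\phi^{p,q}$, can contribute. By the fundamental lemma, transfer at $p$ and $q$ is either zero or a homomorphism of spherical Hecke algebras. It also commutes with twisting by $\chi$. The expansion and (a) follow by induction on $\dim M_{\rm der}$.

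For (b), take $z=y(q)^e$, with $e\geq 1$ such that translation by $z$ fixes $\phi^{p,q}$ and all $\chi\phi_p$. Substituting $\gamma\mapsto z^{-1}\gamma$ in (6) shows that replacing $\phi$ by $\phi(z\,\cdot)$ multiplies $\mathcal S^M$ by $q^{e\langle\Lambda_\Pi,y\rangle}$. It multiplies the $i$-th term of the expansion by $y(c_{i,q})^{-e}$. Linear independence of characters gives (b). ∎

### 4.2. Kottwitz's test functions

Fix an $L$-embedding $\eta:{}^LH\to{}^LG$ for each elliptic endoscopic datum. We need the following properties of $f_m^H=f^H_\infty f^H_{p,m}f^{p,H}$, from [K, §7] and [KSZ].

**(T1)** The function $f^{p,H}$ is a Langlands–Shelstad transfer of $f^p$.

**(T2)** The function $f^H_{p,m}$ is zero unless the datum is unramified at $p$. In that case it is $\chi\phi_m$, with $\chi$ as in §4.1 and independent of $m$. The function $\phi_m$ is spherical, with
$$\hat\phi_m(c)=N\mathfrak p^{md/2}\operatorname{tr}\Bigl(s_H\,r\bigl(\eta'(c)^{[E_{\mathfrak p}:\mathbb Q_p]}\bigr)^m\Bigr),\qquad c\in\hat H\rtimes\mathrm{Frob}_p.$$
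Here $\eta'$ is an unramified twist of $\eta$ at $p$. The operator $s_H$ is given by the semisimple element of the datum and commutes with $r\circ\eta'$. If $\eta$ is unramified at $p$, then $\eta'=\eta$ and $\chi=1$.

**(T3)** The function $f_\infty^H$ is zero unless the elliptic maximal tori of $G_{\mathbb R}$ come from $H$, in which case $H$ is cuspidal. It is then a combination of averaged pseudo-coefficients of discrete series packets $\Pi_\omega(V)$. The finite index set of the $\omega$ and the coefficients do not depend on $V$. The character of the elliptic torus that parametrizes $\Pi_\omega(V)$ is a Weyl conjugate of $-\lambda$ times a character independent of $V$. On the coroots of $H$, the infinitesimal character of $\Pi_\omega(V)$ agrees with the corresponding conjugate of $-(\lambda+\rho)$.

Conventions for transfer factors may invert $s_H$. This does not affect the argument.

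**Lemma 4.2.** *For fixed $m$ and $f^p$, the right side of (I) for $V_t$ is a recurrent sequence in $t$.*

*Proof.* By (6), it suffices to treat $\Phi_L^H(\gamma,\Theta_{\Pi_\omega(V_t)})$ for fixed $\gamma$. After pullback to a $z$-extension and a character twist independent of $t$, the packets are those of [GKM, §4]. The constants in their character formula depend only on the Weyl chamber of the infinitesimal character [GKM, §§3–4]. By (1) and (T3), that chamber does not depend on $t$.

For regular $\gamma$, the sequence is therefore killed by $\prod_{w\in W_H}(u-(w\delta')(\gamma))$, where $\delta'$ is a fixed $W$-conjugate of $-\delta$. By continuity this holds for all $\gamma$. ∎

### 4.3. Removing the Levi terms

Let $L$ be a proper cuspidal Levi subgroup of a cuspidal group $M$, and let $T$ be an elliptic maximal torus of $L_{\mathbb R}$. Since $T$ is not fundamental in $M$, it has a real root.

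Every real root $\alpha$ is orthogonal to the roots of $L$, which are imaginary. Hence $\alpha$ extends to a character of $L$, and $\alpha^\vee$ is central in $L$. Both are defined over $\mathbb Q$, since $L$ is cuspidal. A *chamber* of $T(\mathbb R)$ will mean a set obtained by prescribing a nonzero sign for $\log|\alpha(\gamma)|$ for each real root $\alpha$.

**Lemma 4.3.** *On each chamber, $\Phi_L^M(\cdot,\Theta_\Pi)$ is a finite linear combination of stable discrete series characters $\Theta_{\Pi_i}$ of $L(\mathbb R)$, with $\Lambda_{\Pi_i}\in W_M\Lambda_\Pi$.*

*Proof.* Let $\Delta_L$ be a Weyl denominator for $L$. We use Harish-Chandra's formula as in the proof of [GKM, Lemma 4.1]. On each connected component of the chamber, it expresses $\Phi_L^M$ as a combination of functions $\psi/\Delta_L$. Here $\psi$ is a quasi-character of $T(\mathbb R)$ with $d\psi+\rho_L\in W_M\Lambda_\Pi$.

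The characteristic function of a component of $T(\mathbb R)$ is a combination of characters of $\pi_0T(\mathbb R)$. So one expression of this form holds on the whole chamber.

The group $W_L$ preserves the chamber and, by stability, the function $\Phi_L^M$. Average the expression over $W_L$. Since $d\psi+\rho_L$ is regular, each sum $\sum_{w\in W_L}(\psi/\Delta_L)\circ w$ is, up to sign, a stable discrete series character of $L(\mathbb R)$. ∎

Now let $H$ be cuspidal and unramified at $p$. Suppose $G$ and $H$ are split at $q\ne p$ and $\eta$ is unramified at $q$. On Satake parameters at $q$, the map $\eta$ is translation by an element of $Z(\hat H)$. We absorb this translation into the parametrization for $H$ and its Levi subgroups; it does not change the values of coroots of $H$. Transfer and constant terms at $q$ then become the inclusions
$$\mathbb C[\hat T]^W\subset\mathbb C[\hat T]^{W_H}\subset\mathbb C[\hat T]^{W_L}.$$

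Let $M$ be a Levi subgroup of $H$. Call a spherical function on $M(\mathbb Q_p)$ *$m$-divisible* if, for every $\mathbb Q$-Levi subgroup $L\subset M$ and every $\mathbb Q$-character $\alpha$ of $L$, its constant term on $L$ is supported where $\operatorname{val}_p\alpha\in m\mathbb Z$.

The function $\phi_m$ of (T2) is $m$-divisible. Indeed, $\alpha$ defines a cocharacter of $Z(\hat L)^{\rm Gal}$. If $z^m=1$, then $\hat\phi_m(\alpha(z)c)=\hat\phi_m(c)$ for $c\in\hat L\rtimes\mathrm{Frob}_p$. So multiplying the constant term by $z^{\operatorname{val}_p\alpha}$ does not change it.

Fix a $G$-regular element $y\in X^*(\hat T)$. For $h\in\mathbb C[\hat T]^W$, an *$h$-family* on $M$ is a family of functions
$$\phi_{m,n}=\phi^{p,q}\cdot\chi\phi_{p,m}\cdot\phi_{q,n},\qquad\hat\phi_{q,n}=h\sum_{y'\in O}e^{ny'},$$
where $\phi_{p,m}$ is $m$-divisible and $O\subset Wy$ is stable under $W_M$. The phrase "for $m\gg n\gg0$" means: for each sufficiently large $n$, for all sufficiently large $m$.

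**Proposition 4.4.** *Let $M$ be a cuspidal Levi subgroup of $H$, possibly $H$ itself. Fix $\Pi$ and $\phi^{p,q}$. There is a finite set $\Sigma(M,\Pi,\phi^{p,q})\subset\hat T/W$ with the following properties.*

(a) *If $h$ vanishes on this set, then every $h$-family with this $\phi^{p,q}$ satisfies*
$$\mathcal S^M(\Pi,\phi_{m,n})=\mathcal E^M(\Theta_\Pi,\phi_{m,n})\qquad\text{for }m\gg n\gg0.$$

(b) *Each point of the set has a representative $c$ with $|\alpha^\vee(c)|=q^{-\langle w\Lambda_\Pi,\alpha^\vee\rangle}$, for some root $\alpha$ of $M$ and some $w\in W_M$.*

*Proof.* We use induction on $\dim M$. For each proper cuspidal Levi subgroup $L$ in (6), take all the packets $\Pi_i$ given by Lemma 4.3 for all chambers. Let $\Sigma(M,\Pi,\phi^{p,q})$ be the union, over these pairs $(L,\Pi_i)$, of

- the set $\Sigma(L,\Pi_i,\phi_L^{p,q})$, and
- the parameters at $q$ given by Lemma 4.1 for $(L,\Pi_i,\phi_L^{p,q})$.

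Property (b) follows from the induction hypothesis and from Lemma 4.1(b) applied to a real coroot $\alpha^\vee\in X_*(A_L)$.

For (a), we show that each term of (6) with $L\ne M$ vanishes. Split the constant term of $\phi_{p,m}$ on $L$ according to the signs $\epsilon_\alpha\in\{+,0,-\}$ of $\operatorname{val}_p\alpha$, where $\alpha$ runs over the real roots. Split the constant term of $\phi_{q,n}$ according to the $W_L$-orbits $O'\subset O$. This writes $(\phi_{m,n})_L$ as a finite sum of $h$-families $\phi_{m,n}^{\epsilon,O'}$ on $L$.

Suppose $\gamma\in L(\mathbb Q)$ and $SO_\gamma(\phi_{m,n}^{\epsilon,O'})\ne0$. The Satake isomorphism respects the grading by $\operatorname{val}_q\alpha$. So for $y'\in O'$ the product formula gives
$$\log|\alpha(\gamma)|_\infty=\operatorname{val}_p(\alpha(\gamma))\log p+n\langle\alpha,y'\rangle\log q+O(1).$$
The error term depends only on $\phi^{p,q}$ and $h$.

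If $\epsilon_\alpha=0$, the first term vanishes. Otherwise it has absolute value at least $m\log p$. Also $\langle\alpha,y'\rangle\ne0$, because $y$ is regular. Thus, for $m\gg n\gg0$, the sign of $\log|\alpha(\gamma)|_\infty$ is $\epsilon_\alpha$ if $\epsilon_\alpha\ne0$, and is the sign of $\langle\alpha,y'\rangle$ otherwise.

All the elements $\gamma^{-1}$ that contribute to a given piece therefore lie in one chamber. By Lemma 4.3, the contribution of this piece is a combination of terms $\mathcal E^L(\Theta_{\Pi_i},\phi_{m,n}^{\epsilon,O'})$. By induction, each such term equals $\mathcal S^L(\Pi_i,\phi_{m,n}^{\epsilon,O'})$ for $m\gg n\gg0$. This is zero by Lemma 4.1, since $h$ vanishes at every parameter that occurs. ∎

## 5. Proofs of the main results

**Proof of Theorem 2.** Fix $V$ and $f^p$.

*Step 1: the auxiliary prime.* Choose a finite set of places $S\supset\{\infty,p,\ell\}$ outside which $G$ is unramified and $f$ is the unit of the spherical Hecke algebra. Only the finitely many endoscopic data unramified outside $S$ contribute, even if we change $f$ by spherical functions outside $S$. Choose $q\notin S$ such that $G$ and all these $H$ are split at $q$, and all their embeddings $\eta$ are unramified at $q$. Write $f^p=f^{p,q}1_{K_q}$, and fix a neat level $K=K^{p,q}K_pK_q$ for $f$. We may discard the data with $f_\infty^H=0$ and those ramified at $p$.

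*Step 2: large weight.* We define two finite subsets of $\hat T/W$.

- $\Sigma'_t$ consists of the parameters of $IH^*(V_t)^K$, and the parameters at $q$ given by Lemma 4.1 for all triples $(H,\Pi_\omega(V_t),f^{p,q,H})$.
- $\Sigma_t$ consists of the parameters in Proposition 3.1(b), and all the sets $\Sigma(H,\Pi_\omega(V_t),f^{p,q,H})$.

By Proposition 3.1(a) and Lemma 4.1(a), all the $\Sigma_t'$ lie in one compact set. By (1) and (T3), the exponents in Proposition 4.4(b) have absolute value at least $1+\kappa t$. Together with Proposition 3.1(b), this shows that $\Sigma_t\cap\Sigma_t'=\emptyset$ for large $t$.

Fix such a $t$. Choose $h\in\mathbb C[\hat T]^W$ equal to $0$ on $\Sigma_t$ and to $1$ on $\Sigma'_t$. For $n\ge0$, let $f^{(n)}$ be obtained from $f$ by replacing $1_{K_q}$ with the spherical function whose Satake transform is
$$h\cdot|W|^{-1}\sum_{w\in W}e^{nwy}.$$
The finite parts of the functions $(f^{(n)})^H_m$ form $h$-families, up to the scalar $|W|^{-1}$. For $m\gg n\gg0$ we obtain
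$$\begin{aligned}\operatorname{Tr}(\Phi^m\times f^{(n)}\mid IH^*(V_t))&=\operatorname{Tr}(\Phi^m\times f^{(n)}\mid H_c^*(V_t))\\&=\sum_H\iota(G,H)\,ST_e^H\bigl((f^{(n)})_m^H\bigr)\\&=\sum_H\iota(G,H)\,ST^H\bigl((f^{(n)})_m^H\bigr).\end{aligned}$$
The first equality holds because $h$ acts nilpotently on the kernel and cokernel of $H_c^*(V_t)^K\to IH^*(V_t)^K$. The second is (C). The third is Proposition 4.4(a).

Now compare the two ends of this chain. For fixed $n$, both are recurrent in $m\ge1$: the left because $\Phi$ is invertible, the right by Lemma 4.1 and (T2). So for large $n$ they agree for all $m\ge1$.

For fixed $m$, both ends are finite combinations of sequences $(wy)(c)^n$. So they agree for all $n\ge0$. At $n=0$ the component at $q$ is $h$, which equals $1$ at every parameter occurring on either side. This proves (I) for $V_t$, for our $f$ and for all $m\ge1$.

*Step 3: the original weight.* Fix $m\ge1$, and let $e(t)$ be the difference of the two sides of (I) for $V_t$. By Proposition 3.5, Lemma 4.2 and Lemma 2.1, the sequence $\Delta(t)e(t)$ is tame. By Step 2 it vanishes for large $t$. By Lemma 2.1(b) it vanishes at $t=0$. Since $\Delta(0)\ne0$, we get $e(0)=0$. ∎

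Theorem 1 follows from Theorem 2 and [KSZ, Theorem 1].

**Proof of Corollary 3.** Let $f$ be the idempotent of $K$. Enlarge $S$ so that it contains $\ell$ and so that $K$, the relevant data and their embeddings are unramified outside $S$. Normalize the transfer factors canonically outside $S$. For $p\notin S$, neither the component $f^H_S$ of $f_m^H$ at $S$ nor the operator $s_H$ depends on $\mathfrak p$ or $m$.

Apply the proof of Lemma 4.1 at all places outside $S$ at once. It gives a finite expansion
$$\iota(G,H)\,ST^H(f_S^H\phi^S)=\sum_cb(H,c)\,\hat\phi^S(c)$$
for spherical $\phi^S$. Theorem 1 and (T2) now give
$$\operatorname{Tr}(\Phi^m_{\mathfrak p}\mid IH^*(V)^K)=N\mathfrak p^{md/2}\sum_{H,c}\sum_zb(H,c)\,z\operatorname{tr}\bigl(r_{H,z}(c_{\mathfrak p})^m\bigr),$$
where $c_{\mathfrak p}=c_p^{[E_{\mathfrak p}:\mathbb Q_p]}$. Multiply by $N\mathfrak p^{-ms}/m$ and sum over $m$ and $\mathfrak p$. ∎

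## 6. Arbitrary derived group

If $G_{\rm der}$ is not simply connected, (C) and (I) are formulated as in [KSZ]. Each $H$ is replaced by a $z$-extension $H_1$ with kernel $Z_1$, and the test functions transform by a fixed character of $Z_1(\mathbb A)$. This character does not depend on $V$. Central data of this kind are part of the setting of [A2] and [Pe], and we use (S) in that setting. The central subgroup used in [KSZ] is slightly larger, but it is compact modulo $Z_1(\mathbb A)A_{H_1}(\mathbb R)^0$, so only a normalization changes.

Sections 2 and 3 do not involve endoscopy. In §§4–5, replace $H$ and its Levi subgroups by their preimages in $H_1$, with the following conventions.

1. Cuspidality, the sums over $\gamma$, and the characters $\alpha$ refer to the quotients by $Z_1$. This suffices because roots are trivial on $Z_1$.
2. The Satake parameters at $q$ with the given central character form a coset of $\hat T$ in the dual torus of $H_1$. The endoscopic datum identifies this coset with $\hat T$, by a translation that does not change the values of coroots of $H$.
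3. A real coroot is still defined over $\mathbb Q$, because it takes values in $(H_1)_{\rm der}$ and its image in $H$ is defined over $\mathbb Q$.

With these conventions, (T1)–(T3) and the proofs in §§4–5 apply unchanged. This completes the proofs of Theorems 1 and 2 and Corollary 3.
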